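\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage{bbm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bk}{\mathbbm{k}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
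\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\divi}{\operatorname{div}}

\begin{document}

\title[Constructibility of normalized volumes]{Constructibility of normalized volumes of singularities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized volume is constructible and lower semi-continuous in $\bQ$-Gorenstein flat families of singularities over any Noetherian base, including bases of positive or mixed characteristic. It follows that K-semistability of log Fano pairs is a Zariski open condition over any such base. The proof uses neither resolution of singularities nor the minimal model program.
\end{abstract}

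\maketitle

\section{Introduction}

Let $x$ be a closed point of an $n$-dimensional normal variety $X$ over an algebraically closed field, and let $D\geq 0$ be a $\bQ$-divisor with $K_X+D$ $\bQ$-Cartier. Following Chi Li \cite{li18}, the \emph{normalized volume} of the singularity $x\in(X,D)$ is
\[
\hvol(x,X,D):=\inf_E\ \max\{A_{(X,D)}(E),0\}^n\cdot\vol(\ord_E),
\]
where $E$ runs over the prime divisors over $X$ centered at $x$ and $A_{(X,D)}$ is the log discrepancy. For complex klt singularities this agrees with the infimum over all real valuations, by \cite[Theorem 27]{liu18}. In the form above it makes sense in every characteristic.

For a $\bQ$-Gorenstein flat family of complex klt singularities, Liu \cite[Theorem 2]{liu17} proved that the volume of a given fiber is a lower bound for the volumes over a countable intersection of Zariski neighborhoods. He conjectured that the volume is constructible and lower semi-continuous \cite[Conjecture 1]{liu17}. In characteristic zero, semi-continuity was then proved by Blum and Liu \cite{bl21}, and constructibility by Xu \cite{xu20}; see \cite{hlq23} for real coefficients. Xu's proof rests on boundedness of complements, log resolutions and invariance of log plurigenera, none of which is available in positive characteristic. Our main result is that the conjecture holds over every Noetherian base.

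\begin{thm}\label{main}
Let $T$ be a Noetherian scheme, and let $\pi:(\cX,\cD)\to T$ with a section $\sigma$ be a $\bQ$-Gorenstein flat family of singularities. Then the function
\[
t\longmapsto\hvol(\sigma(\bar t),\cX_{\bar t},\cD_{\bar t})
\]
on $T$ is constructible and lower semi-continuous. In particular, it takes only finitely many values.
\end{thm}

Here $\bar t$ is a geometric point over $t$, and families are understood as in Definition \ref{family}. No prime is inverted, and the fibers are not assumed to be klt, $F$-regular or resolvable. The main point is constructibility. Even in characteristic zero the argument differs from that of \cite{xu20}, since it passes through the fibers of positive characteristic.

Trung and Truong \cite{tt26} recently proved that the Frobenius volumes of the reductions of a complex klt singularity converge to its normalized volume as $p\to\infty$. For the normalized volumes of the reductions, Theorem \ref{main} gives an equality.

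\begin{cor}\label{modp}
Given a model of a complex singularity $x\in(X,D)$ over a finitely generated subring $\Lambda\subset\mathbb C$, all geometric fibers over a dense open subset of $\Spec\Lambda$ have normalized volume $\hvol(x,X,D)$.
\end{cor}

Openness of K-semistability in characteristic zero is due to Xu \cite{xu20} and to Blum, Liu and Xu \cite{blx22}. The problem of extending this part of K-moduli theory to positive and mixed characteristic is contained in a question of \cite[Section 2]{xz26}. We define K-semistability by the valuative criterion of Fujita and Li \cite{fuj19,li17}, recalled in Section \ref{sec_appl}.

\begin{thm}\label{openk}
Let $(\cY,\cE)\to T$ be a $\bQ$-Gorenstein flat family of log Fano pairs over a Noetherian scheme. Then the set of $t\in T$ such that $(\cY_{\bar t},\cE_{\bar t})$ is K-semistable is Zariski open.
\end{thm}

We now outline the proof of Theorem \ref{main}. We express an upper bound for a log discrepancy by inequalities for Wronskian determinants. These inequalities make sense for filtrations and pass to flat limits, so the volume cannot increase under specialization. To show that it is generically constant, we prove two effective statements about a minimizing valuation $v$. A zero estimate (Proposition \ref{zero}) produces $n$ algebraically independent elements of bounded degree in $\gr_v\cO_{X,x}$. It puts the minimizers of a Zariski dense set of fibers on a single birational model, where they can be lifted to the generic fiber. A rigidity statement (Proposition \ref{rigid}), proved with the Frobenius map, then shows that the lift has the same volume as $v$.

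Several ingredients are adapted from earlier work. Our log discrepancy of a real valuation is Temkin's K\"ahler seminorm \cite{tem16}; see \cite{can17} for a different approach in characteristic $p$. The interpolation between two valuations comes from \cite{xz21,blq24}, and Lemma \ref{special}(2) plays the role of the special complements of \cite{lxz22}. We construct minimizers by Blum's generic limit method \cite{blu18}, with versions of the estimates of \cite{li18,els03}. In characteristic zero, their existence and quasi-monomiality are the theorems of \cite{blu18,xu20}.

Section \ref{sec_prelim} collects the preliminaries. Section \ref{sec_filt} compares filtrations with valuations, and Section \ref{sec_min} treats minimizers. The results above are proved in Section \ref{sec_proofs}. Appendix \ref{app} contains an approximation result for valuations.

\section{Preliminaries}\label{sec_prelim}

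\subsection{Notations}
Let $\bk$ be an algebraically closed field, and let $p$ be its characteristic exponent, so $p=1$ in characteristic zero. For a singularity $x\in(X,D)$ of dimension $n\geq1$ we take $X=\Spec R$ affine, with function field $K$, and write $\fm$ for the ideal of $x$. Shrinking $X$, we fix $r\geq 1$ and a rational $r$-canonical form $\omega$ with $\divi(\omega)=-rD$. We abbreviate $\hvol(x,X,D)$ to $\hvol$.

Unless stated otherwise, valuations are real valued and trivial on $\bk$, and inequalities between them are meant on $R$. The set of those centered at $x$ is $\Val_{X,x}$. A \emph{divisorial} valuation is a positive multiple of some $\ord_E$.

Let $y$ be a smooth, not necessarily closed, point of a model $Y$ of $K$, with regular parameters $u_1,\dots,u_\rho$. Every nonzero $f\in\cO_{Y,y}$ is a finite sum
\begin{equation}\label{expansion}
f=\sum_\beta c_\beta u^\beta,\qquad c_\beta\in\cO_{Y,y}^\times .
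\end{equation}
The \emph{monomial} valuation with weights $\xi\in\bR_{>0}^\rho$ is given by $v_\xi(f)=\min_\beta\langle\beta,\xi\rangle$.

A \emph{filtration} is a function $F:R\to[0,\infty]$, positive on $\fm$, such that $F(0)=\infty$, $F(1)=0$, and
\[
F(f+g)\geq\min\{F(f),F(g)\},\qquad F(fg)\geq F(f)+F(g).
\]
Put $\fa_\lambda(F):=\{f\in R: F(f)\geq\lambda\}$. We use the following results, which hold in every characteristic.
\begin{itemize}
\item (\cite{cut13}) For a filtration $F$, the following limits exist and agree:
\[
\vol(F):=\lim_{\lambda\to\infty}\frac{n!\,\ell(R/\fa_\lambda(F))}{\lambda^n}=\lim_{\lambda\to\infty}\frac{\e(\fa_\lambda(F))}{\lambda^n}.
\]
\item (Izumi's inequality, \cite{ree89}) If $v,w\in\Val_{X,x}$ and $v$ is divisorial, then $v\leq Cw$ for some $C$, and $\vol(v)>0$. The same holds for monomial $v$, which is bounded above by a divisorial valuation.
\item (\cite[Theorem 1.1]{kk05}) Let $v$ be a Krull valuation of $K/\bk$ which is \emph{Abhyankar}, meaning that its rational rank and residual transcendence degree add up to $n$. Given finitely many nonzero elements of its valuation ring, there is a model on which $v$ is centered at a smooth point, where these elements are units times monomials in a regular system of parameters.
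\end{itemize}

\subsection{Log discrepancies of valuations}
For $z=(z_1,\dots,z_n)\in K^n$ write $dz=dz_1\wedge\dots\wedge dz_n$ and
\[
J(z):=(dz)^{\otimes r}/\omega\in K.
\]
Then $J(z)\neq0$ exactly when $z$ is a separating transcendence basis. Since $D\geq0$ and $X$ is normal, $J(R^n)\subset R$. For a valuation $v$ define
\[
A_z(v):=\sum_{j}v(z_j)-\frac1r v(J(z)),\qquad A(v):=\sup_{J(z)\neq0}A_z(v).
\]
If $z_j=z_j'/z_j''$, then expanding $\bigwedge_j(d\log z_j'-d\log z_j'')$ shows that
\begin{equation}\label{multilinear}
A_z(v)\leq A_{\tilde z}(v)\quad\text{for some $\tilde z$ with }\tilde z_j\in\{z_j',z_j''\}.
\end{equation}
So it suffices to take the supremum over $z\in R^n$.

Let $\theta_j=z_j\partial/\partial z_j$. For another tuple $f$ we have
\begin{equation}\label{change}
A_f(v)=A_z(v)-v\big(\det(\theta_jf_i/f_i)\big).
\end{equation}
Suppose that $v$ is monomial. Complete $u_1,\dots,u_\rho$ by units to a tuple $u$ whose differentials form a basis of $\Omega_{Y,y}$. The derivations $u_j\partial/\partial u_j$ do not decrease $v$, so $A(v)=A_u(v)$ by \eqref{change}. In particular $A(\ord_E)=A_{(X,D)}(E)$.

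For a separating basis $z$, let $\partial^{[\alpha]}$, $\alpha\in\bN^n$, be the divided power derivatives, and put $\theta_\alpha=z^\alpha\partial^{[\alpha]}$. The Taylor map
\[
\varphi:K\to K[[y_1,\dots,y_n]],\qquad\varphi(f)=\sum_\alpha\theta_\alpha(f)y^\alpha,
\]
is a ring homomorphism. It satisfies
\begin{equation}\label{taylor}
\varphi(z_j)=z_j(1+y_j),\qquad\varphi\circ\theta_\alpha=(1+y)^\alpha\partial_y^{[\alpha]}\circ\varphi.
\end{equation}

\begin{lem}\label{operators}
Assume $A(v)<\infty$ and $J(z)\ne0$. Put $\delta=A(v)-A_z(v)$, and let $f\in K$.
\begin{enumerate}
\item We have $v(\theta_\alpha f)\geq v(f)-np|\alpha|\delta$.
\item Let $p>1$ and $q=p^e$, and write $f=\sum_{0\leq\alpha_j<q}f_\alpha^qz^\alpha$ with $f_\alpha\in K$. Then $v(f_\alpha^qz^\alpha)\geq v(f)-nq\delta$.
\item If in (2) we have $z\in R^n$ and $f\in R$, then $J(z)f_\alpha\in R$.
\end{enumerate}
\end{lem}

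\begin{proof}
Replacing $z_j$ by $f$ in the tuple $z$, we get $v(\theta_jf)\geq v(f)-\delta$ from \eqref{change}. In characteristic zero this proves (1), because $\theta_\alpha=\prod_j\binom{\theta_j}{\alpha_j}$.

Let $p>1$. The projection of $K$ onto $K^pz^\alpha$ is $\prod_j(1-(\theta_j-\alpha_j)^{p-1})$, so it lowers $v$ by at most $n(p-1)\delta$. Decomposing the coefficients repeatedly, the total loss at level $q$ is at most $n(p-1)(1+p+\dots+p^{e-1})\delta$. This proves (2). For (1) with $\alpha\neq0$, choose $q$ with $|\alpha|<q\leq p|\alpha|$, and note that $\theta_\alpha$ acts on $K^qz^\beta$ by the integer $\binom\beta\alpha$.

For (3), the $e$-th iterate of the Cartier operator sends $f\prod_jz_j^{q-1-\alpha_j}dz$ to $f_\alpha\,dz$, and it preserves regular forms on the smooth locus. Hence $\divi(f_\alpha)\geq-\divi(dz)\geq-\divi J(z)$.
\end{proof}

The next statement is proved in Appendix \ref{app}.

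\begin{prop}\label{approx}
Let $w$ be a nontrivial valuation which is nonnegative on $R_\fm$ and has $A(w)<\infty$. For any finite $S\subset K^\times$ and $\epsilon>0$, there is a divisorial $w'\in\Val_{X,x}$ with $|w'-w|<\epsilon$ on $S$ and $A(w')<A(w)+\epsilon$.
\end{prop}

\begin{cor}\label{allval}
If $w\in\Val_{X,x}$ and $A(w)\leq a$ with $0\leq a<\infty$, then $\hvol\leq a^n\vol(w)$.
\end{cor}

\begin{proof}
Apply Proposition \ref{approx} to generators of $\fa_\lambda(w)$. Then $\vol(w')\leq\e(\fa_\lambda(w))/(\lambda-\epsilon)^n$. Let $\epsilon\to0$ and then $\lambda\to\infty$.
\end{proof}

\subsection{$\bQ$-Gorenstein flat families}

\begin{defn}\label{family}
A \emph{$\bQ$-Gorenstein flat family of pairs} over a Noetherian scheme $T$ consists of:
\begin{itemize}
\item a flat separated morphism $\pi:\cX\to T$ of finite type whose geometric fibers are normal varieties of dimension $n\geq1$;
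\item an open set $\cX^\circ\subset\cX$, smooth over $T$, whose complement has codimension at least $2$ in every fiber;
\item a $\bQ$-divisor $\cD$ on $\cX^\circ$ such that, for some $r\geq1$, $r\cD$ is a relative effective Cartier divisor and $\omega_{\cX^\circ/T}^{\otimes r}(r\cD)$ extends to a line bundle on $\cX$.
\end{itemize}
With a section $\sigma$ of $\pi$, it is a \emph{family of singularities}. If $\pi$ is proper and the dual of this line bundle is $\pi$-ample, it is a \emph{family of log Fano pairs}.
\end{defn}

This includes the families of \cite{liu17,bl21}. Locally on $T$ and near $\sigma$, we may assume that $T=\Spec\Lambda_0$, that $\cX=\Spec\cR$, and that the line bundle has a generator $\omega$. We then call the family of singularities \emph{affine}. Note that $\cO(\cX^\circ)=\cR$, because $\cX$ has depth at least $2$ outside $\cX^\circ$.

\section{Comparison of filtrations and valuations}\label{sec_filt}

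\subsection{Wronskians}
For $k\geq1$ put $\nu=\binom{n+k}{n}$ and $M=\binom{n+k}{n+1}$, so that $\sum_{|\alpha|\leq k}\alpha=(M,\dots,M)$. We only use the infinitely many $k$ with $r\mid M$. On the smooth locus, the bundle of $k$-jets of functions has rank $\nu$ and determinant $(\Omega^n)^{\otimes M}$. For $e_1,\dots,e_\nu\in R$, let $[e_1,\dots,e_\nu]\in R$ be the wedge product of their $k$-jets divided by $\omega^{M/r}$. For any separating basis $z$,
\begin{equation}\label{bracket}
[e_1,\dots,e_\nu]=\det(\theta_\alpha e_j)_{|\alpha|\leq k,\,j\leq\nu}\cdot\left(\frac{J(z)}{(z_1\cdots z_n)^r}\right)^{M/r}.
\end{equation}
This bracket is $\bk$-multilinear. For an affine family, the same definition gives a $\Lambda_0$-multilinear bracket on $\cR$ which commutes with base change. For $f\in R^n$, the jets of the monomials $f^\alpha$ are related by a unitriangular matrix to the monomials in the differences $\mathrm{jet}(f_j)-f_j$. Hence
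\begin{equation}\label{monomials}
[f^\alpha:|\alpha|\leq k]=\pm J(f)^{M/r}.
\end{equation}

\begin{defn}
A filtration $F$ is \emph{of type $a\in\bR$} if, for all such $k$ and all $e_j\in R$,
\[
F([e_1,\dots,e_\nu])\geq\sum_jF(e_j)-Ma.
\]
\end{defn}

Every $v\in\Val_{X,x}$ with $A(v)<\infty$ is of type $A(v)$: apply Lemma \ref{operators}(1) to \eqref{bracket} and let $\delta\to0$. For two such valuations, define the filtration
\[
(v*w)(f):=\sup\Big\{\min_j\big(v(f_j)+w(f_j)\big): f=\sum_jf_j,\ f_j\in R\Big\}.
\]
By multilinearity, $v*w$ is of type $A(v)+A(w)$.

To return from filtrations to valuations, we use the following condition on a function $G:R\to[0,\infty]$:
\begin{equation}\label{star}
G(J(f))\geq r\Big(\sum_jG(f_j)-a\Big)\qquad\text{for all }f\in R^n.
\end{equation}

\begin{lem}\label{kernel}
Let $w:R\to[0,\infty]$ be a semivaluation satisfying \eqref{star}, with $w(J(z))<\infty$ for some $z\in R^n$. Then $w$ is finite on $R\setminus\{0\}$, and $A(w)\leq a$.
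\end{lem}

\begin{proof}
Suppose that the prime ideal $\fp=\{w=\infty\}$ is nonzero. As $K$ is algebraic over $\bk(z)$, there is a nonzero $P\in\fp\cap\bk[z]$. Take $P$ of least degree. It is irreducible, so some $\partial P/\partial z_j$ is nonzero and therefore not in $\fp$. Replacing $z_j$ by $P$ in \eqref{star} gives $(\partial P/\partial z_j)^rJ(z)\in\fp$, a contradiction. The bound on $A(w)$ follows from \eqref{star} and \eqref{multilinear}.
\end{proof}

For a filtration $F$ put $\bar F(f):=\lim_mF(f^m)/m$. This is a filtration $\geq F$ which is \emph{homogeneous}, that is, $\bar F(f^m)=m\bar F(f)$. If $G$ is a homogeneous filtration and $G(g)<\infty$, then the increasing limit
\[
G_g(f):=\lim_m\big(G(fg^m)-mG(g)\big)
\]
is a homogeneous filtration $\geq G$ with $G_g(gf)=G(g)+G_g(f)$. These are the standard smoothing procedures for seminorms \cite[\S1.3.2]{bgr84}.

\begin{prop}\label{shilov}
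Let $F$ be a filtration of type $a\geq0$ with $\vol(F)>0$. Let $z\in R^n$, and let $b\in R$ be a nonzero multiple of $J(z)$. Then there is $w\in\Val_{X,x}$ with
\[
w\geq F,\qquad A(w)\leq a,\qquad w(b)=\bar F(b).
\]
In particular, $\hvol\leq a^n\vol(F)$.
\end{prop}

\begin{proof}
First, $\bar F(b)<\infty$. Otherwise, for every $\epsilon>0$ we would have $b^{\lceil\epsilon\lambda\rceil}\in\fa_\lambda(F)$ for large $\lambda$. Since $\ell(R/(b,\fa_\lambda(F)))=O(\lambda^{n-1})$, this would give $\vol(F)=0$.

Next, $\bar F$ satisfies \eqref{star}. Given $c_j<\bar F(f_j)$, there is $C$ with $F(f_j^m)\geq mc_j-C$ for all $m$ and $j$. By \eqref{monomials},
\[
F(J(f)^{M/r})\geq M\sum_jc_j-n\nu C-Ma.
\]
Divide by $M$, and use that $\nu/M\to0$ as $k\to\infty$.

We claim that if a homogeneous filtration $G$ satisfies \eqref{star}, then so does $G_g$. Write $fg^m$ for the tuple $(f_jg^m)_j$. The form $\bigwedge_jd\log(f_jg^m)$ is an affine function of $m$, so
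\[
g^{2nm}\,df=2g^{nm}\,d(fg^m)-d(fg^{2m}).
\]
The polynomial $\prod_{\zeta^r=1}(U-(U_1+\zeta U_2)^r)$, formed over $\mathbb C$, is monic in $U$ and is a homogeneous polynomial in $U,U_1^r,U_2^r$ with integer coefficients. It gives an equation of integral dependence for $g^{2rnm}J(f)$. Since $G$ is homogeneous, we obtain
\[
G(g^{2rnm}J(f))\geq\min\{G(g^{rnm}J(fg^m)),\ G(J(fg^{2m}))\}.
\]
Apply \eqref{star} on the right, subtract $2rnmG(g)$, and let $m\to\infty$. This proves the claim.

Consider the homogeneous filtrations $G\geq\bar F$ which satisfy \eqref{star} and $G(bf)=\bar F(b)+G(f)$ for all $f$. This set contains $\bar F_b$ and is closed under suprema of chains, so it has a maximal element $w$. By the claim, $w_g=w$ whenever $w(g)<\infty$. Thus $w$ is multiplicative. As $w(J(z))\leq w(b)=\bar F(b)<\infty$, Lemma \ref{kernel} applies. The last assertion follows from Corollary \ref{allval}.
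\end{proof}

\subsection{Specializations and field extensions}

\begin{prop}\label{spec}
Pull back an affine family to a valuation ring $O$ with algebraically closed fraction field $L$ and residue field $\bk$. Let $v$ be a valuation on $\cX_L$ centered at the section, with $A(v)<\infty$. For $f\in\cR_\bk$ put
\[
F(f):=\sup\{v(\tilde f):\tilde f\in\cR_O\text{ lifts }f\}.
\]
Then $F$ is a filtration of type $A(v)$, and $\vol(F)=\vol(v)$. Consequently, the normalized volume of the special fiber is at most that of the generic fiber.
\end{prop}

\begin{proof}
Sums, products and brackets commute with reduction, so $F$ is a filtration of type $A(v)$. The $O$-module $\cR_O/(\fa_\lambda(v)\cap\cR_O)$ is torsion free. It is finite, since it is killed by a power of the ideal of the section. Hence it is free of rank $\ell(\cR_L/\fa_\lambda(v))$, and this is the colength of the image of $\fa_\lambda(v)\cap\cR_O$ in $\cR_\bk$. The image lies between $\fa_{\lambda+1}(F)$ and $\fa_\lambda(F)$, so $\vol(F)=\vol(v)$. For the last assertion, take $v$ divisorial and apply Proposition \ref{shilov} with $a=\max\{A(v),0\}$.
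\end{proof}

\begin{cor}\label{generization}
The normalized volume is unchanged by algebraically closed extensions of the ground field. In a family of singularities, it does not increase under specialization of points of $T$.
\end{cor}

\begin{proof}
Base change of divisors shows that it does not increase under an extension $\bk\subset L$. For the reverse inequality, apply Proposition \ref{spec} to a valuation ring of $L$ containing $\bk$ with residue field $\bk$. The second assertion follows, since every specialization is realized by a valuation ring.
\end{proof}

\subsection{Generic limits}\label{sec_limits}
Consider an affine family over a domain $\Lambda_0$. Choose algebra generators $g_1,\dots,g_l$ of $\cR$ in the ideal of the section. Adding one generator to another if necessary, we may assume that every $dg_j$ is nonzero on the generic fiber. Then each $g_j$ is the first entry of an $n$-tuple $z$ of generators with $J(z)\neq0$. Fix one such tuple for each $j$, and let
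\[
H:=\prod_z z_1\cdots z_nJ(z)\in\cR\setminus\{0\}
\]
be the product over these $l$ tuples. We use this notation also for a single singularity, where $\Lambda_0=\bk$.

Let $\Lambda_0\to\bk_i$, $i\in\bN$, be maps to algebraically closed fields such that each nonzero element has nonzero image for all large $i$. Fix a nonprincipal ultrafilter on $\bN$. Limits in $i$ are taken along it, and ``for most $i$'' means for a set of $i$ in the ultrafilter. The ultraproduct $\bK$ of the $\bk_i$ is an algebraically closed field containing $\Lambda_0$. Thus $R_\bK:=\cR\otimes\bK$ is the ring of a geometric generic fiber. Put $R_i:=\cR\otimes\bk_i$.

A finitely generated $\Lambda_0$-subalgebra $\Lambda\subset\bK$ maps to $\bk_i$ for most $i$. So any $f\in R_\bK$ has specializations $f^{(i)}\in R_i$, well defined for most $i$. If $f\neq0$, they are nonzero for most $i$, by generic freeness. Conversely, a sequence of elements of $R_i$ of bounded degree in $g_1,\dots,g_l$ comes from an element of $R_\bK$.

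\begin{lem}\label{limit}
Let $v_i$ be valuations on $R_i$ centered at the section. Assume that $v_i(H)$ is bounded and that $A(v_i)\leq a_i$ with $\lim a_i=a\in\bR$. Then $v_\infty(f):=\lim v_i(f^{(i)})$ is a valuation on $R_\bK$. It is nonnegative on the local ring at the section, and $A(v_\infty)\leq a$.
\end{lem}

\begin{proof}
The limit is a semivaluation which vanishes outside the maximal ideal, satisfies \eqref{star}, and is finite on $H$. Apply Lemma \ref{kernel}.
\end{proof}

\section{Effective properties of minimizers}\label{sec_min}

When $\hvol>0$, a \emph{minimizer} is a valuation $v\in\Val_{X,x}$ with $A(v)=1$ and $\vol(v)=\hvol$.

\subsection{Existence of minimizers}

\begin{prop}\label{exist}
Let $p>1$ and $C>0$. Assume that $w(H)\leq CA(w)$ for all divisorial $w\in\Val_{X,x}$, and put $C_1=C+n(1+C)$. Then $\hvol>0$, and after an algebraically closed field extension there is a minimizer $v$ with $v(H)\leq C$ and
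\begin{equation}\label{proper}
n!\,\ell(R/\fa_\lambda(v))\geq\frac{\lambda^n}{C_1^{n-1}v(\fm)}\geq\frac{\lambda^n}{C_1^n}\qquad\text{for all }\lambda>0.
\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{proper} for every $v\in\Val_{X,x}$ with $A(v)=1$ and $v(H)\leq C$. Among the tuples defining $H$, choose $z$ with $v(z_1)=v(\fm)=:b$. Then $\sum v(z_j)\leq C$ and $\delta=1-A_z(v)\leq1+C$.

Let $f\in\bk[z]$ have order $m\geq1$ at the origin, and let $j=\lfloor(q-1)/m\rfloor$. Then $f^j$ contains a monomial $z^\alpha$ with $|\alpha|<q$. The corresponding coefficient $(f^j)_\alpha\in\bk[z]$ has nonzero constant term, so Lemma \ref{operators}(2) gives $jv(f)\leq v(z^\alpha)+nq\delta\leq qC_1$. Letting $q\to\infty$ yields $v(f)\leq C_1m$.

Thus, for $\mu>0$, the ideal $\fb_\mu=\fa_\mu(v)\cap\bk[z]$ lies in $(z)^{\lceil\mu/C_1\rceil}$. Since $(\fb_\mu:z_1)=\fb_{\mu-b}$,
\[
\ell(\bk[z]/\fb_\mu)-\ell(\bk[z]/\fb_{\mu-b})=\ell(\bk[z]/(z_1,\fb_\mu))\geq\frac{(\mu/C_1)^{n-1}}{(n-1)!}.
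\]
Summing over $\mu=\lambda,\lambda-b,\dots$ proves \eqref{proper}.

It follows that $\hvol\geq C_1^{-n}$. Choose divisorial $v_i$ with $A(v_i)=1$ and $\vol(v_i)\to\hvol$. By \eqref{proper}, $v_i(\fm)\geq c$ for some $c>0$. Fix a tuple $z$ occurring in $H$, and let $h=J(z)$. By Lemma \ref{operators}(2) and (3),
\[
h^q\,\fa_{q(\lambda+C_1)}(v_i)\subset\fa_\lambda(v_i)^q.
\]
Therefore
\[
\ell(R/\fa_\lambda(v_i)^q)\leq\ell(R/\fa_{q(\lambda+C_1)}(v_i))+q\,\ell\big(R/(h,\fm^{q\lceil\lambda/c\rceil})\big).
\]
Letting $q\to\infty$, we obtain
\begin{equation}\label{uniform}
\e(\fa_\lambda(v_i))\leq(\lambda+C_1)^n\vol(v_i)+C_2(\lambda+1)^{n-1},
\end{equation}
with $C_2$ independent of $i$ and $\lambda$.

Let $v$ be the limit of the $v_i$ given by Lemma \ref{limit}, over an ultrapower $\bK$ of $\bk$. It is centered at $x$, with $A(v)\leq1$ and $v(H)\leq C$. For fixed $\lambda$, the ideals $\fa_\lambda(v_i)\supset\fm^{\lceil\lambda/c\rceil}$ are generated in bounded degree. So they are the specializations of an ideal $\fb\subset\fa_\lambda(v)$. By generic freeness of the graded ring associated to $\fb$, we have $\e(\fb)=\e(\fa_\lambda(v_i))$ for most $i$. Now \eqref{uniform} gives $\vol(v)\leq\hvol$. By Corollaries \ref{allval} and \ref{generization}, $v$ is a minimizer.
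\end{proof}

\begin{rem}
The hypothesis holds if $(X,D)$ is klt and $(X,D+\divi H)$ has a log resolution. We do not prove that every klt singularity has positive volume in the absence of a resolution, and we do not need this.
\end{rem}

\subsection{Two consequences of the volume bound}

\begin{lem}\label{gain}
Let $v\in\Val_{X,x}$ and let $F\geq v$ be a filtration. If $F(f)\geq\tau v(f)$ for some $\tau\geq1$ and some nonzero $f\in\fm$, then $\vol(F)\leq\vol(v)/\tau$.
\end{lem}

\begin{proof}
Put $b=v(f)$ and $\ell_\mu=\ell(R/\fa_\mu(v))$. The function $\gamma(\mu):=\ell(R/(f,\fa_\mu(v)))=\ell_\mu-\ell_{\mu-b}$ is nondecreasing. Filtering by the powers of $f$ gives
\[
\ell(R/\fa_\lambda(F))\leq\sum_{j\geq0}\gamma(\lambda-j\tau b)\leq\frac1{\tau b}\int_0^{\lambda+\tau b}\gamma(\mu)\,d\mu\leq\frac{\ell_{\lambda+\tau b}}\tau.\qedhere
\]
\end{proof}

\begin{lem}\label{special}
Assume $\hvol>0$.
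\begin{enumerate}
\item There is $C>0$ with $w(H)\leq CA(w)$ for all divisorial $w\in\Val_{X,x}$.
\item Let $v$ be a minimizer, and let $w\geq v$ be a valuation with $A(w)<\infty$. Then $w\leq\big(1+n(A(w)-1)\big)v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a divisorial $v\in\Val_{X,x}$, and scale so that $A(v)=A(w)=1$. By Izumi's inequality, $v*w$ is bounded above by a multiple of $v$, so it has positive volume. Proposition \ref{shilov} and Lemma \ref{gain} give $\hvol\leq2^n\vol(v)/(1+w(H)/v(H))$.

(2) For $0<s<1$, the filtration $F=((1-s)v)*(sw)$ is of type $1+s(A(w)-1)$ and satisfies $v\leq F\leq w$. By Corollary \ref{allval}, $A(w)>0$ and $\vol(F)\geq\vol(w)>0$. For nonzero $f\in\fm$, the same two results give
\[
1+s\big(w(f)/v(f)-1\big)\leq\big(1+s(A(w)-1)\big)^n.
\]
Compare the derivatives at $s=0$.
\end{proof}

\subsection{A zero estimate}

\begin{prop}\label{zero}
Let $v$ be a minimizer and $\lambda>0$. Let $B\subset\gr_vR$ be the subalgebra generated in degrees $<\lambda$, and let $d=\dim B$. Then
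\[
\ell(R/\fa_\lambda(v))\leq\binom{\lfloor n^2\lambda\rfloor+d}{d}.
\]
\end{prop}

\begin{proof}
Put $k=\lfloor n^2\lambda\rfloor+1$ and $m=\ell(R/\fa_\lambda(v))$, and suppose that $m>\binom{k-1+d}{d}$. We will find an element vanishing to order $k$ at a general point of $\Spec B$, and use it to contradict minimality.

Extend $v$ to $L=\overline K$, with valuation ring $O$ and residue field $\bk'$. As $O^\times$ is divisible, there is a multiplicative section $\mu\mapsto\varpi^\mu$ of $v:L^\times\to v(L^\times)$. Choose $f_1,\dots,f_m\in R$ whose initial forms are a basis of the part of $\gr_vR$ of degree $<\lambda$. Put $\mu_j=v(f_j)$ and $c_j=f_j\varpi^{-\mu_j}\in O^\times$. Write $B=\bk[Z_1,\dots,Z_m]/I$, with $\deg Z_j=\mu_j$.

For a homogeneous polynomial $P$ we have $P(\bar c)=0$ if and only if $v(P(f))>\deg P$, that is, $P\in I$. The nonsmooth locus of the variety $\Spec B$ is cut out by homogeneous Jacobian minors. Hence $\bar c$ is a smooth point of $\Spec B_{\bk'}$, and $B_{\bk'}/(Z-\bar c)^k$ has dimension $\binom{k-1+d}{d}<m$. So there are $b_j\in O^\times\cup\{0\}$, not all zero, such that in $O[Z]$
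\begin{equation}\label{relation}
\sum_jb_jZ_j\in(Z-c)^k+I\,O[Z]+\fm_O\,O[Z].
\end{equation}
Put $e_j=f_j\otimes\varpi^{-\mu_j}$ and $e=\sum b_je_j$, elements of $R\otimes_\bk L$.

Let $s>0$, and choose $z\in R^n$ such that $\delta=1-A_z(v)$ satisfies $np\delta<s$. Extend the Taylor map $L$-linearly to $\varphi:K\otimes_\bk L\to L[[y]]$. If $\varphi(g)=\sum a_\alpha y^\alpha$, put
\[
V(g):=\min_\alpha\big(v(a_\alpha)+s|\alpha|\big).
\]
By Lemma \ref{operators}(1), $V$ is a well defined semivaluation with $V(f\otimes a)=v(f)+v(a)$, and $V(e_j-1\otimes c_j)\geq s-np\delta$. For homogeneous $P\in I$ we have $V(P(e_1,\dots,e_m))=v(P(f))-\deg P>0$. Substituting $Z_j=e_j$ in \eqref{relation} therefore gives
\begin{equation}\label{large}
V(e)\geq\min\{k(s-np\delta),\eta\}=:\kappa,
\end{equation}
where $\eta>0$ does not depend on $s$ or $z$.

On $R'=R\otimes_\bk\bk'$, let $F(g)$ be the supremum of $V$ over the lifts of $g$ to $R\otimes_\bk O$. We claim that $\vol(F)>0$, and in particular that $F(1)=0$. For $t>0$, the finite $O$-module $Q=(R\otimes O)/\{V\geq t\}$ is generated by $\ell(R'/\fa_{t+1}(F))$ elements, by Nakayama's lemma. Since $O$ is a valuation ring, the same is true of every finitely generated submodule. Now $\varphi$ sends $(z\otimes1-1\otimes z)^\alpha$ to $z^\alpha y^\alpha$. These elements, for $v(z^\alpha)+s|\alpha|<t$, generate a direct sum of nonzero cyclic submodules of $Q$. Their number is at least a positive constant times $t^n$, which proves the claim.

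By \eqref{taylor}, $\theta_\alpha$ lowers $V$ by at most $s|\alpha|$. So \eqref{bracket} shows that $F$ is of type $1+ns$. Also $F\geq v'$, where $v'$ is the valuation on $R'$ with $\fa_t(v')=\fa_t(v)\otimes\bk'$. It is a valuation because $\gr_vR\otimes_\bk\bk'$ is a domain.

Let $\mu=\max\{\mu_j:b_j\neq0\}<\lambda$. Then $\varpi^\mu e\in R\otimes O$ reduces to $g=\sum_{\mu_j=\mu}\bar b_jf_j$. We have $v'(g)=\mu$ and $F(g)\geq\mu+\kappa$ by \eqref{large}, so $g\in\fm R'$. Corollary \ref{generization}, Proposition \ref{shilov} and Lemma \ref{gain} now give
\[
\hvol\leq(1+ns)^n\vol(F)\leq\frac{(1+ns)^n}{1+\kappa/\lambda}\,\hvol.
\]
Letting $\delta\to0$ and then $s\to0$, we get $k\leq n^2\lambda$, a contradiction.
\end{proof}

\subsection{Rigidity}

\begin{prop}\label{rigid}
Let $p>1$, let $v$ be a monomial minimizer, and let $z\in R^n$ satisfy $A_z(v)=1$. Put $h=J(z)$, and take
\[
N>\max\{nv(h),v(z_1),\dots,v(z_n)\}.
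\]
If $F$ is a filtration of type $1$ with $F\geq\min\{v,N\}$, then $\vol(F)\leq\vol(v)$.
\end{prop}

\begin{proof}
We first show that a valuation $w\in\Val_{X,x}$ with $A(w)\leq1$ and $w\geq\min\{v,N\}$ satisfies $w\geq v$. Let $c=\inf w(f)/v(f)$, taken over nonzero $f\in\fm$. By Izumi's inequality $c>0$. Lemma \ref{special}(2), applied to $w/c$, gives $w(h)\leq(c+n(1-c))v(h)$, that is,
\begin{equation}\label{upper}
w(h)-v(h)\leq(n-1)(1-c)\,v(h).
\end{equation}

Put $\lambda=N-v(h)$. For nonzero $f\in\fm$ and $q=p^e$, let $m=\lceil q\lambda/v(f)\rceil$. By Lemma \ref{operators} with $\delta=0$, we can write
\[
h^qf^m=\sum_\alpha s_\alpha^qz^\alpha,\qquad s_\alpha\in R,\qquad v(s_\alpha^qz^\alpha)\geq qN.
\]
Since $w(z_j)\geq v(z_j)$ and $w(s_\alpha)\geq\min\{v(s_\alpha),N\}$, every term has $w$-value at least $qN$. Hence $qw(h)+mw(f)\geq qN$. Dividing by $q$, letting $q\to\infty$ and taking the infimum over $f$, we obtain
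\begin{equation}\label{lower}
w(h)-v(h)\geq(1-c)\lambda.
\end{equation}
As $\lambda>(n-1)v(h)$, the inequalities \eqref{upper} and \eqref{lower} force $c\geq1$.

To prove the proposition we may assume $\vol(F)>0$. For nonzero $f\in R$, apply Proposition \ref{shilov} with $b=hf$. By what we just proved, $\bar F(hf)=w(hf)\geq v(f)$. So $h\,\fa_t(v)\subset\fa_t(\bar F)$, and
\[
\ell(R/\fa_t(\bar F))\leq\ell(R/\fa_t(v))+\ell(R/(h,\fa_t(\bar F)))=\ell(R/\fa_t(v))+O(t^{n-1}).
\]
Thus $\vol(\bar F)\leq\vol(v)$. Finally, the $m$-th powers of generators of $\fa_t(\bar F)$ lie in $\fa_{m(t-1)}(F)$ for large $m$, and they generate an ideal of multiplicity $m^n\e(\fa_t(\bar F))$. Hence $\vol(F)\leq\e(\fa_t(\bar F))/(t-1)^n$, which tends to $\vol(\bar F)$ as $t\to\infty$.
\end{proof}

\section{Proofs and applications}\label{sec_proofs}

\subsection{Proofs}
Write $\hvol(t)$ for the normalized volume of the geometric fiber over $t$. Theorem \ref{main} will follow from generic constancy.

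\begin{thm}\label{generic}
Consider an affine family over $T=\Spec\Lambda_0$, where $\Lambda_0$ is a domain of finite type over $\bZ$. Let $\eta$ be the generic point. Then $\hvol(t)=\hvol(\eta)$ for all $t$ in a dense open subset of $T$.
\end{thm}

\begin{proof}
Suppose not. By Corollary \ref{generization}, every dense open subset contains a closed point $t$ with $\hvol(t)<\hvol(\eta)$. In particular $\hvol(\eta)>0$. Since $\Lambda_0$ is countable, there is a sequence $t_i$ of such points along which each nonzero element of $\Lambda_0$ is eventually nonzero. Let $\bk_i$ be algebraically closed extensions of the finite fields $\kappa(t_i)$, and use the notation of Section \ref{sec_limits}.

\medskip
\emph{Step 1: uniform bounds.} There is $C>0$ such that, for most $i$, all divisorial valuations $w$ on $R_i$ centered at the section satisfy $w(H)\leq CA(w)$. Otherwise we could choose $w_i$ with $w_i(H)=1$ and $A(w_i)\leq a_i$, where $\lim a_i=0$. Their limit has $w_\infty(H)=1$ and $A(w_\infty)\leq0$, by Lemma \ref{limit}. Approximating it by Proposition \ref{approx} contradicts Lemma \ref{special}(1) on $R_\bK$.

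After enlarging the fields $\bk_i$, and with them $\bK$, Proposition \ref{exist} gives minimizers $v_i$ on $R_i$ which satisfy $v_i(H)\leq C$ and \eqref{proper}. Since $\vol(v_i)<\hvol(\eta)$, there is $c>0$ with $v_i(\fm)\geq c$. By Lemma \ref{limit}, $\lim v_i(f^{(i)})$ is finite for every nonzero $f\in R_\bK$.

\medskip
\emph{Step 2: a common model.} Choose $\lambda$ with
\[
\frac{\lambda^n}{n!\,C_1^n}>\binom{\lfloor n^2\lambda\rfloor+n-1}{n-1}.
\]
By \eqref{proper} and Proposition \ref{zero}, $R_i$ contains $n$ elements of value $<\lambda$ whose initial forms are algebraically independent. Changing them modulo $\fm^{\lceil\lambda/c\rceil}$, we may take them of bounded degree in the $g_j$. They are then the specializations of elements $f_1,\dots,f_n\in R_\bK$.

The formula $v^*(f)=(v_i(f^{(i)}))_i$ defines a Krull valuation of $\operatorname{Frac}R_\bK$, trivial on $\bK$, with values in the ultrapower of $\bR$. The value of a polynomial in $f_1,\dots,f_n$ is the least value of its terms, because this holds for the $v_i$. So $v^*$ is Abhyankar on $\bK(f_1,\dots,f_n)$, and hence on its finite extension $\operatorname{Frac}R_\bK$.

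By \cite{kk05}, there are a smooth $\bK$-algebra $S\supset R_\bK$ inside the valuation ring of $v^*$ and elements $u_1,\dots,u_n\in S$ with the following properties:
\begin{itemize}
\item the $du_j$ form a basis of $\Omega_{S/\bK}$, and $u_{\rho+1},\dots,u_n$ are units;
\item $\fp=(u_1,\dots,u_\rho)$ is prime, and it is the center of $v^*$;
\item each $f_j$ is a unit times a monomial in $u_1,\dots,u_\rho$.
\end{itemize}
Descend these data to a finitely generated $\Lambda_0$-algebra $\Lambda\subset\bK$. After enlarging $\Lambda$, on every geometric fiber over $\Spec\Lambda$ the ring $S$ is a smooth domain birational to the fiber of $\cR$, the $du_j$ form a basis, and $\fp$ is prime. Each $\xi\in\bR_{>0}^\rho$ then defines a monomial valuation $v_\xi$ on every geometric fiber. By spreading out the expansions \eqref{expansion}, we also obtain the following.
\begin{itemize}
\item[($\dagger$)] Given finitely many nonzero $f\in\operatorname{Frac}R_\bK$, we can enlarge $\Lambda$ so that, for every $\xi$, the value $v_\xi(f)$ is the same on all geometric fibers.
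\end{itemize}

For most $i$, the valuation $v_i$ is nonnegative on the fiber $S_i$ over $\bk_i$, and the vector $\xi_i:=(v_i(u_1),\dots,v_i(u_\rho))$ has positive entries. Sending $U_j$ to the initial form of $u_j$ defines a homomorphism
\[
(S_i/\fp_i)[U_1,\dots,U_\rho]\longrightarrow\gr_{v_i}S_i.
\]
Its source is a domain of dimension $n$. Its image contains the $n$ algebraically independent initial forms of the $f_j^{(i)}$. So it is injective. This means that $v_i$ is centered at $\fp_i$ and equals $v_{\xi_i}$. In particular $A_u(v_i)=1$.

\medskip
\emph{Step 3: lifting a minimizer.} Write each $u_j$ as a quotient of elements of $R_\bK$. By \eqref{multilinear}, which involves only $2^n$ tuples, there is $z\in R_\bK^n$ with $A_{z^{(i)}}(v_i)=1$ for most $i$. By Step 1, a single number $N$ satisfies the hypothesis of Proposition \ref{rigid} for $v_i$ and $z^{(i)}$, for most $i$.

Fix an integer $m\geq N/c$. Let $W_i\subset R_i$ be the space of polynomials of degree at most $m$ in the $g_j$. Choose a basis of $W_i$ compatible with the filtration by $v_i$. For most $i$, these bases are the specializations of a finite set $\mathcal B\subset R_\bK$. Enlarge $\Lambda$ so that $\mathcal B\subset\cR_\Lambda$ and ($\dagger$) holds for $\mathcal B$, the $g_j$ and $J(u)$. Now fix one index $i$ for which all the above statements hold.

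Choose a valuation ring $O\supset\Lambda$ with algebraically closed fraction field $L$ and residue field $\bk_i$, inducing the map $\Lambda\to\bk_i$. It exists by extension of places, after adjoining indeterminates that lift a transcendence basis of $\bk_i$ over the image of $\Lambda$. Let $v'$ be the monomial valuation $v_{\xi_i}$ on the geometric generic fiber $\cX_L$. By ($\dagger$), it is centered at the section, it has $A(v')=A_u(v')=1$, and $v'(f)=v_i(f^{(i)})$ for $f\in\mathcal B$.

Let $F$ be its specialization to $R_i$, as in Proposition \ref{spec}. Then $F$ is of type $1$, and $F\geq v_i$ on $W_i$. Since $W_i$ contains the $g_j$, both $F$ and $v_i$ are at least $N$ on $\fm^m$. As $R_i=W_i+\fm^m$, we get $F\geq\min\{v_i,N\}$. By Corollary \ref{allval} and Propositions \ref{spec} and \ref{rigid},
\[
\hvol(\eta)\leq\vol(v')=\vol(F)\leq\vol(v_i)=\hvol(t_i).
\]
This contradicts the choice of $t_i$.
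\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{modp}]
The theorem is local on $T$, so we may assume that the family is affine. By Noetherian approximation \cite[\S\S8, 9, 11]{ega}, it is pulled back from an affine family over a base of finite type over $\bZ$. By the first part of Corollary \ref{generization}, it suffices to treat such a base. Theorem \ref{generic} and Noetherian induction show that $\hvol(t)$ is constructible. The sets $\{t:\hvol(t)>a\}$ are then constructible and, by Corollary \ref{generization}, stable under generization. Hence they are open. Corollary \ref{modp} follows from constancy near the generic point and invariance under field extensions.
\end{proof}

\begin{rem}
For constructibility alone, it is enough that $K_{\cX_t}+\cD_t$ be $\bQ$-Cartier for each $t\in T$. Indeed, by spreading out from the generic fiber, the family is then $\bQ$-Gorenstein over a dense open subset of every integral subscheme of $T$.
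\end{rem}

\subsection{Applications}\label{sec_appl}
Theorem \ref{main}, applied to $X\times X\to X$ with the diagonal section, gives the following.

\begin{cor}
Let $X$ be a normal variety over an algebraically closed field, and let $D\geq0$ be a $\bQ$-divisor with $K_X+D$ $\bQ$-Cartier. Then $x\mapsto\hvol(x,X,D)$ is constructible and lower semi-continuous on the closed points of $X$.
\end{cor}

Let $(Y,E)$ be a log Fano pair of dimension $n-1\geq1$ over $\bk$. It is \emph{K-semistable} if every prime divisor $\Gamma$ over $Y$ satisfies
\[
A_{(Y,E)}(\Gamma)\geq S(\Gamma):=\frac1{(-K_Y-E)^{n-1}}\int_0^\infty\vol(-K_Y-E-t\Gamma)\,dt.
\]
Suppose that $rE$ is integral and $L=-r(K_Y+E)$ is Cartier. Let $x\in(X,D)$ be the vertex of the affine cone, with ring $R=\bigoplus_{m\geq 0}H^0(Y,mL)$. In characteristic zero, the next result is due to Li, Liu and Xu \cite{li17,ll19,lx20}.

\begin{prop}\label{cone}
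We have $\hvol(x,X,D)\leq r^{-1}(-K_Y-E)^{n-1}$, with equality if and only if $(Y,E)$ is K-semistable.
\end{prop}

\begin{proof}
For a prime divisor $\Gamma$ over $Y$ and numbers $b>0$, $c\geq0$, let $v_{b,c}$ be the graded valuation with value $bm+c\,\ord_\Gamma(f)$ on $f\in H^0(Y,mL)$. It is monomial on the total space of $L^{-1}$ over a model containing $\Gamma$, and
\[
A(v_{b,c})=b/r+cA_{(Y,E)}(\Gamma).
\]
By \cite{bc11}, the normalized vanishing orders $\ord_\Gamma/m$ on $H^0(Y,mL)$ equidistribute to a compactly supported probability measure $\mu$ on $[0,\infty)$, whose mean is $rS(\Gamma)$. Summing over the degrees gives
\[
A(v_{b,c})^n\vol(v_{b,c})=\frac{(-K_Y-E)^{n-1}}r\int\left(\frac{b+crA_{(Y,E)}(\Gamma)}{b+c\tau}\right)^nd\mu(\tau).
\]
Taking $c=0$ proves the inequality. If equality holds, the derivative at $c=0$ is nonnegative, so $A_{(Y,E)}(\Gamma)\geq S(\Gamma)$.

Conversely, assume K-semistability. Then $A(v_{b,c})>0$, and the integral is at least $1$ by Jensen's inequality. Let $v\in\Val_{X,x}$ be divisorial, and put $a=\max\{A(v),0\}$. The lowest degree forms of the ideals $\fa_\lambda(v)$ define a graded filtration $F$ with $\vol(F)=\vol(v)$. We take $\omega$ homogeneous. The bracket of lowest degree forms is then zero or the lowest degree form of the bracket, so $F$ is of type $a$.

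Given $\lambda>\epsilon>0$, Propositions \ref{shilov} and \ref{approx} provide a divisorial $w\in\Val_{X,x}$ with $A(w)<a+\epsilon$ and $w\geq\lambda-\epsilon$ on $\fa_\lambda(F)$. Let $w'$ be the graded valuation which agrees with $w$ on homogeneous elements. By multilinearity, $A(w')$ is computed by tuples of homogeneous elements, so $A(w')\leq A(w)$. The restriction of $w$ to $\bk(Y)$ is divisorial or trivial. Hence $w'$ is some $v_{b,c}$, where $b>0$ because $L$ is ample. Since the ideal $\fa_\lambda(F)$ is graded, $w'\geq\lambda-\epsilon$ on it. Therefore
\[
r^{-1}(-K_Y-E)^{n-1}\leq A(w')^n\vol(w')\leq(a+\epsilon)^n\frac{\e(\fa_\lambda(F))}{(\lambda-\epsilon)^n}.
\]
The right side tends to $a^n\vol(v)$ as $\epsilon\to0$ and $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{openk}]
Let $\psi:\cY\to T$ be the structure map. Take $r$ so divisible that $\cL=-r(K_{\cY/T}+\cE)$ is a line bundle whose positive powers have no higher cohomology on the fibers. The cone $\Spec_T\bigoplus_{m\geq0}\psi_*\cL^{\otimes m}$ is then flat over $T$, and its formation commutes with base change. The complement of the vertex section is a $\mathbb G_m$-torsor over $\cY$ on which $\cL$ becomes trivial. So the cone, with the pullback of $\cE$, is a $\bQ$-Gorenstein flat family of singularities.

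The number $r^{-1}(-K_{\cY_t}-\cE_t)^{n-1}$ is locally constant. By Proposition \ref{cone}, the K-semistable locus is the set where $\hvol(t)$ is at least this number. By Theorem \ref{main}, $\hvol(t)$ is lower semi-continuous and takes finitely many values, so this set is open.
\end{proof}

\appendix
\section{Approximation by divisorial valuations}\label{app}

\begin{proof}[Proof of Proposition \ref{approx}]
We first approximate $w$ without controlling the log discrepancy. Let $S'\subset K^\times$ be finite, fix $b\in K^\times$ with $w(b)>0$, and take $m\gg0$. For each $f\in S'$ choose $j\in\bZ$ with
\[
(j-1)w(b)<mw(f)<(j+1)w(b).
\]
Let $R'$ be generated over $R$ by $b$ and the elements $f^mb^{1-j}$ and $f^{-m}b^{j+1}$. These generators have positive value, and the center of $w$ on $R$ is contained in $\fm$. So they generate, together with $\fm$, a maximal ideal of $R'$. A divisorial valuation centered at this ideal satisfies the same inequalities. After rescaling it, we obtain a $\bQ$-valued divisorial $w_1\in\Val_{X,x}$ which is as close to $w$ on $S'$ as we wish.

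We now modify such a $w_1$. Choose $z$ with $\delta=A(w)-A_z(w)$ small, and a rational $s$ with $np\delta<s<\epsilon/2n$. Enlarge $S$ to contain the $z_j$, $J(z)$ and generators of $R$ lying in $\fm$. Write $K=\bk(z,\zeta)$, and let $G(z,\zeta)=0$ be the irreducible polynomial relation. It is separable in $\zeta$. Write the elements of $S$ as quotients of nonzero elements $P(z,\zeta)$, with $P$ in a finite set $\cP$ of polynomials.

For a valuation $w_1$ of $K$, let $\hat w_1$ be its Gauss extension to $K(y_1,\dots,y_n)$ with $\hat w_1(y_j)=s$. By Lemma \ref{operators}(1), for $f\in K^\times$ the series $\varphi(f)$ converges for $\hat w$, and $\hat w(\varphi(f)-f)>w(f)$. Let $Q\in K[y]$ be a truncation of $\varphi(\zeta)$. For $P\in\cP\cup\{G\}$, write
\[
P\big(z_1(1+y_1),\dots,z_n(1+y_n),Q+U\big)=\sum_jP_jU^j,\qquad P_j\in K[y].
\]
As the truncation gets longer, each $P_j$ converges for $\hat w$. Moreover $P_0\to\varphi(P(z,\zeta))$, $G_0\to0$, and $G_1$ has a nonzero limit. So we can choose $C>0$, and then $Q$, such that
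\begin{gather*}
\hat w(P_j)>-C\ \text{ for all }P\in\cP\cup\{G\}\text{ and all }j,\qquad\hat w(G_1)<C,\qquad\hat w(G_0)>4C,\\
w(P(z,\zeta))<\min\{C,\ \hat w(P_0-P(z,\zeta))\}\quad\text{for }P\in\cP.
\end{gather*}
These strict inequalities involve the values of $w$ at only finitely many elements. Choose $w_1$ as in the first paragraph so that they hold for $w_1$, and so that $|w_1-w|<\epsilon$ on $S$ and $A_z(w_1)<A(w)+\epsilon/2$.

By Hensel's lemma, $\sum G_jU^j$ has a root $U_0$ with $\hat w_1(U_0)>3C$ in the completion $\hat K$ of $(K(y),\hat w_1)$. Define an embedding $\varphi_1:K\to\hat K$ by $z_j\mapsto z_j(1+y_j)$ and $\zeta\mapsto Q+U_0$, and put $w'=\hat w_1\circ\varphi_1$. The inequalities above give $w'(P(z,\zeta))=w_1(P(z,\zeta))$ for $P\in\cP$. So $w'=w_1$ on $S$, and $w'$ is centered at $x$.

Since $s$ is rational, $\hat w_1$ is divisorial on $K(y)$, and hence on the finite extension $K(y,U_0)$. Its nontrivial restriction to the subfield $\varphi_1(K)$ is again divisorial, by Abhyankar's inequality. Thus $w'$ is divisorial.

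Finally, the derivation $(1+y_j)\partial/\partial y_j$ extends continuously to $\hat K$ and lowers $\hat w_1$ by at most $s$. Under $\varphi_1$ it agrees with $\theta_j$ on $\bk(z)$, and therefore on the separable extension $K$. So $w'(\theta_jf)\geq w'(f)-s$ for all $f\in K$. By \eqref{change},
\[
A(w')\leq A_z(w')+ns=A_z(w_1)+ns<A(w)+\epsilon.\qedhere
\]
\end{proof}

\end{document}
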